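\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{known}{Theorem}
\newtheorem*{coro}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathscr O}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\WW}{\mathfrak W}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tp}{\mathrm{temp}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\iso}{\xrightarrow{\sim}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
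\DeclareMathOperator{\Hom}{Hom}

\title{Anabelian rigidity of Berkovich annuli and of metric skeletons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a complete algebraically closed non-archimedean field of mixed characteristic $(0,p)$, we prove that the profinite fundamental group of an annulus determines its length exactly, and that the tempered fundamental group determines the annulus up to isomorphism. Gaulhiac had recovered the length from the tempered group with an error smaller than $\frac{2p}{p-1}$. We also prove that every isomorphism between the tempered groups of two analytically hyperbolic curves induces an isometry of their skeletons. For algebraic curves, this removes the Mumford hypothesis from a theorem of Lepage.

\bigskip
\textbf{Keywords:} Anabelian geometry, Berkovich curves, tempered fundamental group, metric skeleton, Swan conductor, theta divisor.
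\end{abstract}

\tableofcontents

\section*{Introduction}

The fundamental group of a curve over an algebraically closed field carries no Galois action. Over a $p$-adic field it nevertheless retains some geometry, which raises the following question:
\begin{center}
\textit{Which lengths on a Berkovich curve can be read from its fundamental group?}
\end{center}

Let $k$ be a complete algebraically closed non-archimedean field of mixed characteristic $(0,p)$, with lengths normalised by $|p|=p^{-1}$. Mochizuki \cite{Mzk} showed that Andr\'e's tempered group $\pi_1^\tp$ \cite{And} of a hyperbolic curve determines the dual graph of its stable reduction. Lepage recovered the metric when all the components are rational.

\begin{known}[\cite{Lep1}]
An isomorphism between the tempered groups of two hyperbolic Mumford curves over $\overline\Q_p$ induces an isometry between the graphs of their stable reductions.
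\end{known}

Over $\overline\Q_p$, resolution of non-singularities gives access to the underlying topological space \cite{Lep2,MT}. The moduli have been recovered for punctured Tate curves \cite{Lep2} and in genus $0$ \cite{Tsu}.

For curves which need not be algebraic, Gaulhiac \cite{Gau1} introduced the class of \emph{analytically hyperbolic} curves. He reconstructed the relatively compact edges of their skeleton, and also the open edges for the subclass of \emph{analytically anabelian} curves. In \cite{Gau2} he asked whether the tempered group determines the metric on the skeleton of such a curve, and whether it determines the length $\ell(\CC)$ of an annulus $\CC$. He obtained the following estimate.

\begin{known}[\cite{Gau2}]
If two annuli have isomorphic tempered groups, then their lengths are both infinite, or are both finite and differ by less than $\frac{2p}{p-1}$.
\end{known}

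We answer both questions. In Theorems \ref{A} and \ref{B} the two curves may be defined over different fields with the same residue characteristic.

\bigskip
\textbf{Lengths of annuli.} There is no error term, and finite coverings suffice.

\begin{main}\label{A}
If $\CC_1$ and $\CC_2$ are annuli with $\pi_1^\alg(\CC_1)\simeq\pi_1^\alg(\CC_2)$, then $\ell(\CC_1)=\ell(\CC_2)$. This holds in particular if their tempered groups are isomorphic.
\end{main}

\textbf{Metric skeletons.} The next result allows points of positive genus, a boundary, an infinite skeleton and arbitrary open edges.

\begin{main}\label{B}
Let $X_1$ and $X_2$ be analytically hyperbolic curves. Every isomorphism $\pi_1^\tp(X_1)\iso\pi_1^\tp(X_2)$ induces, functorially, an isomorphism of metric graphs $S^\an(X_1)\iso S^\an(X_2)$.
\end{main}

\begin{coro}
The tempered group of any hyperbolic algebraic curve over $k$ determines the dual graph of its stable reduction, together with the thickness of every node.
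\end{coro}

Theorem \ref{B} also yields the invariants of an annulus other than its length, namely which ends are closed and the radii modulo $|k^\times|$.

\begin{main}\label{C}
Two $k$-analytic annuli are isomorphic if and only if their tempered fundamental groups are isomorphic.
\end{main}

\textbf{Method.} The depth of a $\mu_p$-torsor is a convex function on the skeleton of an annulus, with values in $[0,\frac p{p-1}]$. The fundamental group knows when this function is affine, and when two affine depth functions cross. We count how many crossings can be stacked one above another. This gives the length approximately, and the approximation becomes exact along Kummer coverings. Rescaling by these coverings is an idea of \cite{Gau2}. The proof of Theorem \ref{A} is contained in Section \ref{sec:depth}.

For an edge of a larger curve, the torsors must come from coverings of the whole curve. As in Lepage's work, we use torsors whose depth decreases along a long path. The difficulty is to cross the vertices of positive genus with slope exactly $-1$. We do this in Section \ref{sec:waves}, by means of the theta divisors of Raynaud \cite{Ray} and Tamagawa \cite{Tam}. Theorems \ref{B} and \ref{C} are proved in Section \ref{sec:metric}.

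\section{Berkovich analytic curves}

Put $\val=-\log_p|\cdot|$, and fix a homomorphism $s\mapsto\varpi^s$ from $\val(k^\times)$ to $k^\times$ with $\val(\varpi^s)=s$. Fix also a prime $q\neq p$, and write
\[
c=\frac p{p-1},\qquad h(U)=\dim H^1(U,\Z/q\Z).
\]
A \emph{curve} is a connected, separated, quasi-smooth, strictly $k$-analytic curve. A \emph{covering} is connected and finite \'etale. An \emph{annulus} is a curve isomorphic to $\{|T|\in I\}$ for an interval $I\subset\mathbb R_{>0}$; its length is $\log_p(\sup I/\inf I)$. Isomorphisms of groups are topological.

\subsection{Skeletons and models}\label{ss:skeleton}

We use the structure theory of \cite{Duc}. The skeleton $S^\an(X)$ is the locally finite metric graph formed by the points lying in no open disk. A point $x$ of type $2$ has a smooth projective residual curve $C_x$, of genus $g(x)$. The closed points of $C_x$ correspond to the branches at $x$, apart from finitely many \emph{missing} points when $x$ is in the boundary. For $x\in S^\an(X)$, let $n(x)$ be the number of missing points plus the number of branches of the skeleton at $x$.

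The \emph{nodes} are the boundary points, the points of positive genus and the branching points of the skeleton. They cut the skeleton into edges, called \emph{vicinal} if they are relatively compact and \emph{cusps} otherwise. The part $\CC_e$ of $X$ retracting onto an edge $e$ is an open annulus if $e$ is vicinal, and an increasing union of open annuli in general. The nodes and the vicinal edges form the \emph{truncated skeleton}. If $U$ is non-compact, without boundary, and has a finite non-empty skeleton, then
\begin{equation}\label{eq:h}
h(U)=1+\sum_{x\text{ node}}\bigl(2g(x)-2+n(x)\bigr).
\end{equation}

A node is \emph{hyperbolic} if $2g(x)-2+n(x)>0$. For a non-proper curve this is automatic away from the boundary. The curve is \emph{analytically hyperbolic} if it has a node and all its nodes are hyperbolic. Under a covering $Y\to X$, the preimage of $S^\an(X)$ is a subgraph of $S^\an(Y)$, and the points above a hyperbolic node are hyperbolic nodes. So coverings of analytically hyperbolic curves are analytically hyperbolic. A covering of degree $d$ between two annuli multiplies lengths by $d$.

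A \emph{triangulation} is a locally finite set $S$ of points of type $2$ whose complement consists of relatively compact open disks and of relatively compact open annuli with two distinct endpoints. It corresponds to a semistable formal model with smooth components. Its graph has vertex set $S$, and can be chosen to subdivide $S^\an(X)$ when the latter is non-empty; a cusp then becomes an infinite chain. A missing point of a component can be \emph{filled in} with a smooth point. To do so, one glues along a smooth affine open subset, using the uniqueness of smooth formal lifts.

\subsection{The tempered fundamental group}

The open subgroups of finite index of $\pi_1^\tp(X)$ are the tempered groups of the coverings of $X$, and its profinite completion is $\pi_1^\alg(X)$ \cite[III.2.1]{And}. Let $\Pi'(X)$ be the projective limit of the discrete quotients of $\pi_1^\tp(X)$ having a torsion-free normal subgroup of finite index prime to $p$.

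For a node $v$, let $\pi_v$ be the prime-to-$p$ fundamental group of $C_v$ minus the $n(v)$ points defined above. For an edge $e$, let $\pi_e\simeq\widehat\Z^{(p')}$ be the prime-to-$p$ fundamental group of $\CC_e$. It is an inertia subgroup of $\pi_v$ at each endpoint $v$ of $e$.

\begin{thm}[{\cite[\S3]{Gau1}, \cite[Theorem 3.7]{Mzk}}]\label{thm:graph}
Let $X$ be analytically hyperbolic. Then $\Pi'(X)$ is the tempered fundamental group of the graph of groups $(\pi_v,\pi_e)$, and these groups embed in it. Consider its action on the universal pro-covering of the graph.
\begin{enumerate}
\item The stabilisers of the vertices are pairwise distinct, and are exactly the non-abelian maximal compact subgroups.
\item The stabilisers of two distinct vertices meet non-trivially if and only if these are adjacent. Their intersection is then the stabiliser of the edge joining them.
\item The stabilisers of two distinct edges meet trivially.
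\end{enumerate}
\end{thm}

Let $X_1,X_2$ be analytically hyperbolic and let $\varphi:\pi_1^\tp(X_1)\iso\pi_1^\tp(X_2)$. By the theorem, $\varphi$ induces an isomorphism $\phi$ of truncated skeletons. The same holds for every pair of coverings $Y_1,Y_2$ which correspond under $\varphi$, equivariantly for their automorphism groups over $X_1,X_2$.

\begin{lem}\label{lem:transfer}
\begin{enumerate}
\item A node or vicinal edge of $Y_1$ lies above a given node or vicinal edge $z$ of $X_1$ if and only if its image in $Y_2$ lies above $\phi(z)$. A vicinal edge of $Y_1$ lies above $S^\an(X_1)$ if and only if its image lies above $S^\an(X_2)$.
\item Let $e$ be a vicinal edge of $X_1$. There is a bijection between the connected components of the preimage of $\CC_e$ in $Y_1$ and those of the preimage of $\CC_{\phi(e)}$ in $Y_2$. It is compatible with further coverings, and preserves $h$ and the degree.
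\end{enumerate}
\end{lem}

\begin{proof}
Consider the morphism $\Pi'(Y)\to\Pi'(X)$. For a node $y$, the image of $\pi_y$ is open in a conjugate of $\pi_v$ if $y$ lies above the node $v$, and is abelian otherwise. For an edge $e'$, the image of $\pi_{e'}$ is open in a conjugate of $\pi_e$ if $e'$ lies above the edge $e$, and is trivial if $e'$ lies above a disk. So (1) follows from Theorem \ref{thm:graph}.

Remove from $S^\an(Y)$ the nodes lying above nodes of $X$. The components in (2) correspond to those components of the remaining graph which contain an edge above $e$. These graphs are finite and all their edges are vicinal in $Y$. This gives the bijection, and (1) gives its compatibility. At each of their nodes, $\pi_y^{\mathrm{ab}}$ has rank $2g(y)+n(y)-1$, so $h$ is preserved by \eqref{eq:h}. Finally, take a Galois covering $Z\to X$ dominating $Y$, and a component $V$ of $Z$ above the given component. The degree of the latter is the index of the stabiliser of $V$ in $\mathrm{Gal}(Z/Y)$ inside its stabiliser in $\mathrm{Gal}(Z/X)$.
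\end{proof}

\section{Depth of torsors and lengths of annuli}\label{sec:depth}

\subsection{The depth function}

We identify $\mu_p$ with $\Z/p\Z$ and write $H^1(X,\mu_p)$ additively. Let $X_f$ be the torsor attached to a class $f$. At a point $x$ of type $2$ or $3$, the \emph{depth} of $f$ is
\[
\delta_f(x)=c-\min\bigl(c,\ \sup\nolimits_F\val(F-1)\bigr)\in[0,c],
\]
where $F$ runs over the representatives of $f$ in $\mathscr H(x)^\times/\mathscr H(x)^{\times p}$. We have $\delta_{f+g}\leqslant\max(\delta_f,\delta_g)$, with equality wherever $\delta_f\ne\delta_g$. For example, if $p\nmid m$ and $|aT^m|<1$ on an annulus, the class of $1+aT^m$ has depth $\max(0,c-\val(aT^m))$ on the skeleton.

Suppose that $x$ has type $2$ and $\delta_f(x)>0$. One attaches to $f$ a non-zero rational differential form $\omega_f(x)$ on $C_x$, as follows.
\begin{itemize}
\item If $\delta_f(x)=c$, take a representative with $|F|=1$. Then $\omega_f(x)=d\widetilde F/\widetilde F$ is logarithmic.
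\item If $\delta_f(x)=c-s<c$, there is a representative $1+\varpi^su$ with $|u|=1$ and $d\widetilde u\neq0$. Then $\omega_f(x)=d\widetilde u$ is exact.
\end{itemize}
This construction is additive on the classes of depth at most $t$, if those of depth less than $t$ are sent to $0$. It commutes with automorphisms.

The next proposition is classical. It translates the properties of the different of $X_f\to X$, which equals $|p|^{\delta_f/c}$; see \cite{CTT,BT}.

\begin{prop}\label{prop:depth}
\begin{enumerate}
\item The function $\delta_f$ is continuous and piecewise affine on segments. If $x$ has type $2$ and $\delta_f(x)>0$, its slope along a branch $b$ at $x$ is $-1-\ord_b\omega_f(x)$.
\item The form $\omega_f(x)$ is regular at every branch which belongs to an open disk with boundary point $x$.
\item Let $U$ be an open annulus on which $f\neq0$. On its skeleton, $\delta_f$ is convex and not identically zero. Moreover $h(U_f)=1+(p-1)\kappa$, where $\kappa\leqslant\infty$ is the total increase of the slope of $\delta_f$.
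\end{enumerate}
\end{prop}

\begin{proof}
Continuity and piecewise affineness are proved in \cite[\S4]{CTT}. For the slope when $\delta_f(x)<c$, modify the representative by a $p$-th power so that $\ord_b\widetilde u=1+\ord_bd\widetilde u$, an integer prime to $p$. The representative then computes the depth along $b$. The logarithmic case is similar.

Let $U$ be a relatively compact open disk or annulus with $U_f$ connected. The Riemann--Hurwitz formula \cite[Theorem 6.2.7]{CTT} reads
\[
1-h(U_f)=p\,(1-h(U))-(p-1)\textstyle\sum m,
\]
where $m$ runs over the slopes of $\delta_f$ towards the ends of $U$. For a disk, $h(U_f)\geqslant0$ gives $m\geqslant1$, which is (2). For an annulus, $h(U_f)\geqslant1$ gives convexity, and we obtain the formula in (3). If $\delta_f$ vanished identically, $U_f$ would be an annulus of degree $p$ over $U$. It would then be residually inseparable along the skeleton, which forces positive depth. A general open annulus is treated by exhaustion.
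\end{proof}

\subsection{Crossings and ladders}

Let $A$ be any annulus. For $f\in H^1(A,\mu_p)$ non-zero, \emph{define} $\kappa(f)$ by
\[
h(A_f)=1+(p-1)\kappa(f),
\]
and put $\kappa(0)=0$. If $A$ has a closed end, then $f$ extends to a slightly larger open annulus $U$, and $h(A_f)=h(U_f)$ when $U$ is small enough \cite[\S4.3]{Ber}. Thus $\kappa(f)$ is always the total increase of the slope of $\delta_f$, counted on a small neighbourhood of the skeleton.

\begin{defi}
A \emph{crossing} on $A$ is a triple $(f,g,g')$ in $H^1(A,\mu_p)$ such that $\kappa$ vanishes on the four \emph{members} $f,g,g',g+g'$, and
\[
\kappa(f+g)=\kappa(f+g')=\kappa(f+g+g')=2.
\]
A \emph{ladder of height $M$} is a family of $M$ crossings such that $\kappa(u+u')=0$ whenever $u$ and $u'$ are members of two different crossings.
\end{defi}

\begin{prop}\label{prop:ladder}
If $A$ carries a ladder of height $M\geqslant1$, then $M\ell(A)\leqslant c$.
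\end{prop}

\begin{proof}
After enlarging $A$ slightly, we may assume it is open. Identify its skeleton with an open interval $J$. Every member has an affine depth function on $J$. For two members $u,u'$, there are two cases.
\begin{itemize}
\item If $\delta_u\neq\delta_{u'}$, then $\delta_{u+u'}=\max(\delta_u,\delta_{u'})$. So $\kappa(u+u')$ is the absolute value of the difference of the slopes if the two graphs meet, and is $0$ otherwise.
\item If $\delta_u=\delta_{u'}$ and $\kappa(u+u')\neq0$, then $\delta_{u+u'}<\delta_u$ on all of $J$. Indeed, a convex function which lies below an affine function and touches it at an interior point is equal to it.
\end{itemize}

The four members of a crossing cannot all have the same depth function. Otherwise the second case, together with the identity
\[
f=(f+g)+(f+g')-(f+g+g'),
\]
would give $\delta_f<\delta_f$. So each crossing has two members whose graphs meet and whose slopes differ by $2$. As depths are bounded, $J$ has finite length. These two segments cut out an interval of $[0,c]$ above each endpoint of $J$, and the lengths of the two intervals add up to $2\ell(A)$.

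Segments chosen from different crossings are equal or disjoint, by the first case. They cannot be equal, since each of them meets its own partner. Hence the $M$ pairs of segments lie one above another, and above each endpoint of $J$ their intervals have disjoint interiors. Therefore $2M\ell(A)\leqslant2c$.
\end{proof}

The same computation gives a way to build ladders. Suppose that the skeleton of an open annulus is parametrised by $t\in\,]0,\lambda[$, and that for $0\leqslant j<M$ we have classes with
\begin{equation}\label{eq:ladder}
\delta_{f_j}=c-j\lambda-t,\qquad
\delta_{g_j}=\delta_{g'_j}=\delta_{g_j+g'_j}=c-(j+1)\lambda+t.
\end{equation}
The $j$-th pair of segments crosses at $t=\lambda/2$ and stays in the band $]c-(j+1)\lambda,\,c-j\lambda[$. So the triples $(f_j,g_j,g'_j)$ form a ladder. They remain a ladder on every subannulus containing the point $t=\lambda/2$.

\begin{prop}\label{prop:exist}
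If $M\ell(A)<c$, then $A$ carries a ladder of height $M$.
\end{prop}

\begin{proof}
Choose a rational $\lambda>\ell(A)$ with $M\lambda<c$. Embed $A$ in $\{0<\val T<\lambda\}$ so that its skeleton contains the point $\val T=\lambda/2$. Choose $\zeta\in k$ with $|\zeta|=|1+\zeta|=1$. The classes of
\[
1+\varpi^{j\lambda}T,\qquad 1+\varpi^{(j+1)\lambda}T^{-1},\qquad 1+\zeta\varpi^{(j+1)\lambda}T^{-1}
\]
satisfy \eqref{eq:ladder}.
\end{proof}

\subsection{The length of an annulus}

\begin{proof}[Proof of Theorem \ref{A}]
Let $n$ be prime to $p$. An annulus $\CC$ has a unique cyclic covering $\CC_n$ of degree $n$. It is the Kummer covering \cite[6.3.5]{Ber}, an annulus of length $\ell(\CC)/n$. Let $\Pi_n\subset\pi_1^\alg(\CC)$ be the corresponding subgroup. Then $H^1(\CC_n,\mu_p)=\Hom(\Pi_n,\Z/p\Z)$, and for $f\neq0$ we have
\[
1+(p-1)\kappa(f)=\dim\Hom(\ker f,\Z/q\Z).
\]
So the supremum $M_n$ of the heights of the ladders on $\CC_n$ depends only on the group $\pi_1^\alg(\CC)$.

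By Propositions \ref{prop:ladder} and \ref{prop:exist}, $M_n=\infty$ if $\ell(\CC)=0$, and $M_n=0$ if $\ell(\CC)=\infty$. In the remaining case, $cn/\ell(\CC)-1\leqslant M_n\leqslant cn/\ell(\CC)$. In all cases
\[
\ell(\CC)=\frac p{p-1}\,\lim_{n\to\infty,\ p\nmid n}\frac n{M_n}.\qedhere
\]
\end{proof}

\section{Torsors with prescribed depth}\label{sec:waves}

The goal of this section is the following existence statement.

\begin{prop}\label{prop:wave}
Let $X$ be a curve with a triangulation. Let $v_0,\dots,v_m$, with $m\geqslant1$, be the vertices of a path of length less than $c$ in its graph, with edges $e_1,\dots,e_m$. Assume that every other path from $v_0$ to $v_m$ is strictly longer, and that $g(v_j)\geqslant2$ for $j<m$.

Then there are a Galois covering $Y\to X$ of degree prime to $p$, a section of it over the annulus $\CC_{e_m}$, and a class $f\in H^1(Y,\mu_p)$ whose pull-back by this section has depth $c-d(v_0,\cdot)$ on $e_m$.
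\end{prop}

\subsection{Exact forms on residual curves}

Let $C$ be a smooth projective connected curve of genus $g$ over $\widetilde k$, with Jacobian $J$ and absolute Frobenius $F$. The sheaf of locally exact forms is $B=F_*\OO/\OO$. For distinct points $P,Q$, the locally exact forms which have at most a double pole at $P$, no other pole, and a zero at $Q$ form the sheaf
\[
B_{P,Q}=F_*\OO(P-2Q)/\OO(-Q).
\]

\begin{lem}[Raynaud, Tamagawa]\label{lem:theta}
Let $g\geqslant1$. For $L$ in a dense open subset of $J$, we have $H^0(B\otimes L)=H^0(B_{P,Q}\otimes L)=0$.
\end{lem}

\begin{proof}
The first vanishing is \cite[Th\'eor\`eme 4.1.1]{Ray}. The second is the case of the divisor $P+(p-2)Q$ in \cite[Theorem 2.5]{Tam}. Here is a proof of this case, by Raynaud's method.

The spaces $H^1(L(-Q))$ and $H^1(F_*\OO(P-2Q)\otimes L)=H^1(L^p(P-2Q))$ are the fibres of vector bundles $E,E'$ of rank $g$ on $J$. We need the natural map $\alpha:E\to E'$ to be generically injective. Near the origin, the coboundary of $L\to L|_Q$ defines a section $\sigma$ of $E$, which vanishes at the origin.

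If $\alpha(\sigma)$ vanishes at $L$, then $L^p(P)$ has a non-zero section whose derivative, for the canonical connection of $F^*L$, vanishes at $Q$. This closed condition holds for only finitely many $L$. Indeed, the $L$ with $L^p(P)\simeq\OO(R)$ for some $R\in C$ form a curve. Every component of this curve has a point with $R=Q$, and there the section has a simple zero at $Q$.

So the coordinates of $\sigma$ and of $\alpha(\sigma)$ are two systems of parameters of the regular local ring $\OO_{J,0}$, related by the matrix of $\alpha$. The determinant of such a matrix is non-zero.
\end{proof}

Let $N=p^r-1\geqslant2$ and $G=\mu_N$. A point $L\in J[N]$ defines an \'etale $G$-torsor $C_L\to C$, with algebra $\bigoplus_{i\bmod N}L^i$. Let $\chi$ be the character by which $G$ acts on the summand $L$. The characters $\chi^{p^a}$, $0\leqslant a<r$, define an idempotent of $\Z_p[G]$. We denote its image on a module $M$ by $M^\chi$, and speak of $\chi$-forms and $\chi$-classes.

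The regular exact $\chi$-forms on $C_L$ make up the space $\bigoplus_aH^0(B\otimes L^{p^a})$. We call $L$ \emph{ordinary} if this space is zero. In that case Frobenius is bijective on $H^1(C_L,\OO)^\chi$, and the Cartier operator is bijective on $H^0(C_L,\Omega^1)^\chi$.

\begin{lem}\label{lem:ordinary}
\begin{enumerate}
\item For every $C$ and every $N$ as above, there is an ordinary $L\in J[N]$.
\item Let $g\geqslant2$ and $P\neq Q$. For all large $r$, there is an ordinary $L$ of exact order $N$ such that:
\begin{enumerate}
\item if a non-zero exact $\chi$-form on $C_L$ has at most double poles above $P$ and no other pole, then it is non-zero at some point above $Q$;
\item some regular logarithmic $\chi$-form is non-zero at some point above $Q$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
(1) The case $g=0$ is clear. Otherwise, put $B_r=F^r_*\OO/\OO$, a bundle of rank $N$ and Euler characteristic $0$. The bundle $B_r\otimes L$ is filtered with graded pieces $F^a_*(B\otimes L^{p^a})$. By Lemma \ref{lem:theta}, the locus where $H^0(B_r\otimes L)\neq0$ is therefore the support of a determinantal divisor. This divisor is linearly equivalent to $N$ times a translate of the classical theta divisor.

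Such a divisor never contains $J[N]$, for $N\geqslant2$ prime to $p$ \cite[Theorem A]{Hos}. Choose $L\in J[N]$ outside it. The composite of the Frobenius maps
\[
H^1(L)\to H^1(L^p)\to\dots\to H^1(L^{p^r})
\]
is bijective, and all these spaces have the same dimension. So each map is bijective, and $L$ is ordinary.

(2) Let $Z\subsetneq J$ be a closed subset containing the exceptions to Lemma \ref{lem:theta} and the curve $\{\OO(Q-R):R\in C\}$. It contains $O(N^{2g-2})$ points of $J[N]$; see \cite[\S4.3]{Ray}. Multiplication by $p$ permutes $J[N]$, and at least $N^{2g}/2$ points have exact order $N$. So for large $r$ there is an $L$ of exact order $N$ with $L^{p^a}\notin Z$ for all $a$.

This $L$ is ordinary, and (a) holds because $\bigoplus_aH^0(B_{P,Q}\otimes L^{p^a})=0$. By Riemann--Roch, $\Omega^1\otimes L$ has a section which does not vanish at $Q$. The regular logarithmic $\chi$-forms are the fixed vectors of the Cartier operator, which is bijective, so they span $H^0(C_L,\Omega^1)^\chi$. This gives (b).
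\end{proof}

\subsection{Ordinary torsors on a formal model}

Let $X$ be a curve without boundary, with a triangulation $S$ and formal model $\mathfrak X$. Choose an ordinary $L_x$ of order dividing $N$ on each component $C_x$, and write $C'_x$ for its torsor. Glue these torsors at the double points. The result lifts to an \'etale $G$-torsor $\mathfrak Y\to\mathfrak X$, whose generic fibre $Y$ splits over every edge. When all the components are rational, we also allow $G=1$, with $M^\chi=M$.

Exhaust $S$ by finite connected sets $S_i$, such that $S_{i+1}$ contains $S_i$ and its neighbours. Let $\WW_i\subset\mathfrak Y$ be the complement of the components which are not above $S_i$. Fill in the missing points downstairs and extend the torsor. This embeds $\WW_i$ in a proper semistable curve $\overline\WW_i$ with an action of $G$. We denote the generic fibres by $W_i$ and $\overline W_i$.

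For a $\chi$-class $f$ and a vertex $x$, let $\Delta_f(x)$ be the largest depth of $f$ at a point above $x$. If $\Delta_f(x)>0$, the forms at the points of largest depth, extended by $0$, define a non-zero $\chi$-form on $C'_x$. We denote it by $\omega_f(x)$.

\begin{lem}\label{lem:ascent}
Let $f$ be a $\chi$-class on $\overline W_i$ and $x\in S_i$, or a $\chi$-class on $W_{i+1}$ and $x\in S_i$. Assume $0<\Delta_f(x)<c$. Then $\omega_f(x)$ has a pole. Every pole lies above a double point, and if the corresponding edge is $e=[x,x']$, then
\[
\Delta_f(x')\geqslant\Delta_f(x)+\ell(e).
\]
\end{lem}

\begin{proof}
The form is exact and non-zero, so it has a pole because $L_x$ is ordinary. A pole of an exact form has order at least $2$. By Proposition \ref{prop:depth}, it lies on a lift of an edge, along which the depth is convex with initial slope at least $1$.
\end{proof}

From now on the indices $s,t,\sigma,\eta,\epsilon$ are positive elements of $\val(k^\times)$. Put $\UU_s=1+\varpi^s\OO$. For $s<c$, consider the following complexes of Zariski sheaves, in degrees $0$ and $1$:
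\[
\KK=[\OO^\times\xrightarrow{\,p\,}\OO^\times]\ \supset\ \KK_s=[\UU_{s/p}\xrightarrow{\,p\,}\UU_s].
\]
Multiplication by $p$ is null-homotopic on these complexes and on their quotients, so the $\chi$-parts of their hypercohomology groups are defined.

An element of $\HH^1(\KK)$ is a line bundle with a trivialisation of its $p$-th power. It defines a $\mu_p$-torsor on the generic fibre. Let $H_s(i)\subset H^1(W_i,\mu_p)^\chi$ be the image of $\HH^1(\WW_i,\KK_s)^\chi$. Its elements satisfy $\Delta_f\leqslant c-s$ on $S_i$.

\begin{lem}\label{lem:vanish}
For $0<s<c$, we have $\HH^2(\overline\WW_i,\KK_s)^\chi=\HH^2(\WW_i,\KK_s)^\chi=0$.
\end{lem}

\begin{proof}
The underlying spaces are noetherian of dimension $1$. So $\HH^2$ is the cokernel of $p:H^1(\UU_{s/p})\to H^1(\UU_s)$, and restriction from $\overline\WW_i$ to $\WW_i$ is surjective on $H^1$. It suffices to treat $\overline\WW_i$.

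Its Jacobian $\mathcal J$ is a semi-abelian scheme over $k^\circ$. The group $H^1(\UU_t)$ consists of the points of $\mathcal J(k^\circ)$ which are trivial modulo $\varpi^t$. The graded pieces of this filtration are copies of $V=H^1(\overline\WW_i\otimes\widetilde k,\OO)$. Frobenius is injective on $V^\chi$, since it is so on the cohomology of the dual graph and on each $H^1(C'_x,\OO)^\chi$.

Let $y\in H^1(\UU_s)^\chi$. Multiplication by $p$ on $\mathcal J$ is flat and quasi-finite, so $y=pz$ for some $z$ with trivial reduction. We may replace $z$ by its $\chi$-part. Suppose that $z$ has exact level $t<s/p$, with leading term $\bar z\in V^\chi\setminus\{0\}$. As $t<\frac1{p-1}$, the point $pz$ has leading term $F(\bar z)\neq0$ at level $pt<s$. This is a contradiction, so $z\in H^1(\UU_{s/p})$.
\end{proof}

The next proposition passes from the compact curves $W_i$ to $Y$. It is what allows us to assume nothing on the ends of $X$.

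\begin{prop}\label{prop:patch}
Let $0<s<c$, and let $f_i\in H^1(W_i,\mu_p)$ satisfy $f_j|_{W_i}-f_i\in H_s(i)$ for all $j\geqslant i$. For every $n_0$, there is an $i\geqslant n_0$ such that $f_i|_{W_{n_0}}$ extends to $Y$.
\end{prop}

\begin{proof}
We may assume that $S$ is infinite. Then $W_i$ is affinoid and lies in the interior of $W_{i+1}$.

\medskip
\emph{Step 1: thin layers.} Suppose $\eta\leqslant\sigma$ and $\sigma+\eta\leqslant1+\sigma/p$. The binomial formula gives
\[
\KK_\sigma/\KK_{\sigma+\eta}\simeq\BB:=[\OO/\varpi^{\eta/p}\xrightarrow{\,u\mapsto u^p\,}\OO/\varpi^\eta].
\]
This is a complex of $k^\circ$-modules, where $a$ acts on the first term by $a^{1/p}$. If $\sigma-\epsilon$ satisfies the same conditions, the natural map from the layer at $\sigma$ to the layer at $\sigma-\epsilon$ is multiplication by $\varpi^\epsilon$.

We use the real-valued length of torsion $k^\circ$-modules \cite{NR}. It is additive, and $k^\circ/I$ has length $\inf\val(I)$. In particular, a module of length less than $\epsilon$ is killed by $\varpi^\epsilon$.

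Fix $m$, and let $I_j$ be the image of $\HH^1(\WW_j,\BB)\to\HH^1(\WW_m,\BB)$. We claim that $I_{m+1}$ has finite length. The module $H^1(\WW_{m+1},\OO)$ is finitely generated, being a quotient of $H^1(\overline\WW_{m+1},\OO)$. Hence the image of $\OO(\WW_{m+1})$ has finite colength in $\HH^1(\WW_{m+1},\BB)$. Moreover, the image of $\OO(\WW_{m+1})$ in $\OO(\WW_m)/\varpi^\eta$ has finite length, because restriction from $W_{m+1}$ to $W_m$ is completely continuous. This proves the claim.

The lengths of the decreasing modules $I_j$ therefore converge. So for every $\epsilon$ there is an $m'>m$ such that
\begin{equation}\label{eq:ML}
\varpi^\epsilon I_{m'}\subset I_j\qquad\text{for all }j\geqslant m'.
\end{equation}

\emph{Step 2: approximation.} We prove the following statement.
\begin{quote}
$(*)$ Let $0<s'<s<c$ and $n\geqslant1$. There is an $i>n$ such that, for all $j\geqslant i$ and all $u\in H_s(i)$, some $u'\in H_{s'}(j)$ satisfies $\Delta_{u-u'}=0$ on $S_n$.
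\end{quote}
Choose $t\in\,]s,c[$ such that $c-t$ is less than the length of every edge meeting $S_n$. Choose $\eta\leqslant\min(s',1-t/c)$ and $\epsilon\leqslant\min(\eta/2,s-s')$. Step 1 then applies to $\sigma$ and $\sigma-\epsilon$, for every $\sigma\in[s,t]$.

Given $m$, take $m'$ as in \eqref{eq:ML}, and let $j\geqslant m'$. Consider a $\chi$-class in $\HH^1(\WW_{m'},\KK_\sigma)$. By \eqref{eq:ML}, its image in $\HH^1(\WW_m,\KK_{\sigma-\epsilon}/\KK_{\sigma+\eta-\epsilon})$ is the restriction of a $\chi$-class on $\WW_j$. By Lemma \ref{lem:vanish}, the latter lifts to $\HH^1(\WW_j,\KK_{\sigma-\epsilon})^\chi$. Thus, after restriction to $W_m$,
\[
H_\sigma(m')\subset H_{s'}(j)+H_{\sigma+\eta/2}(m).
\]
Apply this for $\sigma=s,\,s+\eta/2,\dots$ until $t$ is passed, choosing the indices backwards from $m=n+1$. We obtain an $i$ such that $H_s(i)\subset H_{s'}(j)+H_t(n+1)$ on $W_{n+1}$, for all $j\geqslant i$.

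An element of $H_t(n+1)$ has depth at most $c-t$ on $S_{n+1}$. By Lemma \ref{lem:ascent} and the choice of $t$, it has depth $0$ on $S_n$. This proves $(*)$.

\medskip
\emph{Step 3: passage to the limit.} Choose $s=s_{n_0}>s_{n_0+1}>\dots>0$. Let $(i_n)$ be an increasing sequence such that $i_n$ satisfies $(*)$ for the data $s_{n+1}<s_n$ and $n+1$. We construct classes $F_n\in f_{i_n}+H_{s_n}(i_n)$, starting with $F_{n_0}=f_{i_{n_0}}$. Given $F_n$, apply $(*)$ to $u=F_n-f_{i_{n+1}}$ with $j=i_{n+1}$, and put $F_{n+1}=f_{i_{n+1}}+u'$.

The class $F_n-F_{n+1}$ has depth $0$ on $S_{n+1}$. By Proposition \ref{prop:depth}(3), it is trivial on the annuli leaving $W_n$. So its restriction to $W_n$ extends by the trivial torsor to a class $z_n$ on $Y$. The restrictions of $F_n+\sum_{n_0\leqslant m<n}z_m$ to the $W_n$ are compatible. They glue to a torsor on $Y$ which extends $f_{i_{n_0}}|_{W_{n_0}}$.
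\end{proof}

\subsection{Propagation along a path}

\begin{proof}[Proof of Proposition \ref{prop:wave}]
By filling in the missing points, we may assume that $X$ has no boundary. At the end we restrict to the original curve, and keep the component of $Y$ containing the section.

Let $P_j$ and $Q_j$ be the points of $C_{v_j}$ given by $e_j$ and $e_{j+1}$; for $j=0$, take any $P_0\neq Q_0$. For $r$ large, choose $L_{v_j}$ by Lemma \ref{lem:ordinary}(2) for each $j<m$. At all the other vertices choose $L_x$ by Lemma \ref{lem:ordinary}(1). Form $\mathfrak Y$ as above, with $S_1$ containing the path and its neighbours. There is a single point of $Y$ above $v_j$ for $j<m$.

\medskip
\emph{Construction of the torsor.} Let $\omega=d\Phi/\Phi$ be a regular logarithmic $\chi$-form on $C'_{v_0}$ which is non-zero at some point above $Q_0$. After multiplying $\Phi$ by a $p$-th power, we may assume that it takes the value $1$ at the double points. Its divisor is $p\bar E$ for some $\bar E$. Lift $\bar E$ to a horizontal divisor $E$ in the smooth locus.

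The function $\Phi$, extended by $1$ on the other components, trivialises $\OO(-pE)$ on the special fibre. For $s>0$ small enough, this trivialisation lifts modulo $\varpi^s$, in such a way that it remains equal to $1$ away from $C'_{v_0}$. We obtain classes in $\HH^1(\overline\WW_i,\KK/\KK_s)$, whose restrictions to the $\WW_i$ are compatible.

By Lemma \ref{lem:vanish}, their $\chi$-parts lift to $\HH^1(\overline\WW_i,\KK)^\chi$. Let $f_i$ be the resulting classes on $\overline W_i$. They have depth $c$ above $v_0$, with form $\pm\omega$, and depth less than $c$ above every other vertex. Moreover $f_j-f_i\in H_s(i)$ on $W_i$, for $j\geqslant i$. By Proposition \ref{prop:patch}, one of the $f_i|_{W_1}$ extends to $Y$. It remains to compute the depth of $f=f_i$ on $\overline W_i$.

\medskip
\emph{Upper bound.} Let $x$ be a vertex with $\Delta_f(x)>0$. Apply Lemma \ref{lem:ascent} repeatedly. The depth increases strictly and the graph is finite, so we reach $v_0$. Hence
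\begin{equation}\label{eq:upper}
x\text{ is joined to }v_0\text{ by a path of length at most }c-\Delta_f(x).
\end{equation}

\emph{Induction along the path.} Put $d_j=d(v_0,v_j)$. We show, for $j<m$, that $\Delta_f(v_j)=c-d_j$, and that $\omega_f(v_j)$ is regular and non-zero at some point above $Q_j$. This holds for $j=0$.

Assume it for $j$, and consider the lift of $e_{j+1}$ given by such a point. The depth starts along it with slope $-1$. By convexity it stays at least equal to $c-d(v_0,\cdot)$, which is positive. By \eqref{eq:upper}, equality holds at the far end. So it holds on the whole lift, and $\Delta_f(v_{j+1})=c-d_{j+1}$. If $j+1=m$, this lift is the required section.

Suppose $j+1<m$. All the lifts of $e_{j+1}$ have the same endpoints. By convexity, the depth leaves $v_{j+1}$ along each of them with slope at most $1$. So the exact form $\omega_f(v_{j+1})$ has at most double poles above $P_{j+1}$.

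It has no other pole. Indeed, by Lemma \ref{lem:ascent} and \eqref{eq:upper}, a pole above another edge would give a path from $v_0$ to $v_{j+1}$ ending with that edge and of length at most $d_{j+1}$. This contradicts the hypothesis on the path. Lemma \ref{lem:ordinary}(2a) now completes the induction.
\end{proof}

\section{Anabelianity of the metric skeleton}\label{sec:metric}

We use two consequences of Theorem \ref{thm:graph}.

First, given open subgroups of finitely many $\pi_v$, there is a Galois covering of degree prime to $p$ whose subgroup meets each $\pi_v$ inside the given subgroup. This is because $\pi_v$ is compact and embeds in $\Pi'(X)$. So we can make the genus above given nodes at least $2$, and the degree above a given edge arbitrarily large.

Second, cyclic coverings of degree prime to $p$ can be built from coverings of the residual curves whose ramification matches along the edges.

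\subsection{Vicinal edges}

\begin{prop}\label{prop:global}
Let $e$ be a vicinal edge of an analytically hyperbolic curve $X$. For arbitrarily large $d$, there are a covering $Y\to X$ and a component $A$ of the preimage of $\CC_e$ with the following properties. It is an annulus of degree $d$ over $\CC_e$, and it carries a ladder of height at least $cd/\ell(e)-1$ made of restrictions of classes on $Y$.
\end{prop}

\begin{proof}
Pass to a covering of degree prime to $p$ in which the endpoints of an edge above $e$ have genus at least $2$. If this edge is a loop, pass to a topological double covering to separate its endpoints. Then take a $\Z/q\Z$-covering which splits over all the edges and is connected over both endpoints. We obtain two distinct nodes $v,w$ of genus at least $2$, joined by two edges $e',e''$ above $e$ of the same length.

Next take a $\mu_n$-covering, with $n>2$ prime to $p$, which is totally ramified along the cycle $e'\cup e''$ and split over the other edges. Keep the names $v,w,e',e''$ for their unique preimages. The edges $e',e''$ now have length $\lambda=\ell(e)/d$, where $d$ is their degree over $e$ and tends to infinity with $n$. For large $n$, all the other edges at $v$ and $w$ are longer than $\lambda$.

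Finally, let $X'$ be the cyclic topological covering of degree $R>c/\lambda$ obtained by cutting $e''$ and joining $R$ copies in a ring. The cycle $e'\cup e''$ lifts to a cycle with vertices $v_j$, $j\in\Z/2R\Z$, and edges of length $\lambda$. Within one copy, $e'$ is strictly shorter than every other path from $v$ to $w$. Hence every arc of the lifted cycle of length less than $c$ satisfies the hypotheses of Proposition \ref{prop:wave}.

Let $A$ be the annulus of the edge $[v_0,v_1]$, and let $t$ be the distance to $v_0$ on this edge. A generator of $\mu_n$ lifts to an automorphism $\tau$ of $X'$ which fixes the cycle. It acts on $A$ by $T\mapsto\zeta T$, with $\zeta$ of order $n$.

Call a class on $A$ \emph{global} if it is the pull-back of a class on a covering of $X'$ by a section over $A$. Global classes are stable under $\tau^*$. By taking fibre products, finitely many of them can be realised on a single covering, with a single section.

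Let $M$ be the largest integer with $M\lambda<c$, and let $0\leqslant j<M$. Apply Proposition \ref{prop:wave} to the paths $v_{-j},\dots,v_0,v_1$ and $v_{j+1},\dots,v_1,v_0$. We obtain global classes $f_j$ and $g_j$, of depths $c-j\lambda-t$ and $c-(j+1)\lambda+t$. Put $g'_j=\tau^*g_j$.

At a point of type $2$ of the edge, let $z$ be the residual coordinate. By Proposition \ref{prop:depth}, $\omega_{g_j}$ is a constant multiple of $z^{\pm1}dz/z$. So $\omega_{g'_j}=\widetilde\zeta^{\pm1}\omega_{g_j}$. Since $\widetilde\zeta\neq-1$, the classes $g_j$, $g'_j$ and $g_j+g'_j$ have the same depth. Thus \eqref{eq:ladder} holds, and we have a ladder of height $M\geqslant c/\lambda-1$.
\end{proof}

\begin{prop}\label{prop:vicinal}
Let $\varphi:\pi_1^\tp(X_1)\iso\pi_1^\tp(X_2)$, with $X_1,X_2$ analytically hyperbolic. Then $\ell(\phi(e))=\ell(e)$ for every vicinal edge $e$ of $X_1$.
\end{prop}

\begin{proof}
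Take $A_1\subset Y_1$, of degree $d$, as in Proposition \ref{prop:global}. Let $A_2\subset Y_2$ correspond to it under Lemma \ref{lem:transfer}. It has degree $d$ over $\CC_{\phi(e)}$, and $h(A_2)=1$. By \eqref{eq:h} it contains no node, so it is an annulus, of length $\ell(\phi(e))/d$.

The isomorphism $\varphi$ identifies $H^1(Y_1,\mu_p)$ with $H^1(Y_2,\mu_p)$. Apply Lemma \ref{lem:transfer} to the torsors attached to corresponding classes. It shows that their restrictions to $A_1$ and $A_2$ vanish simultaneously and have the same $\kappa$. So the ladder on $A_1$ gives a ladder of the same height on $A_2$. By Proposition \ref{prop:ladder},
\[
\Bigl(\frac{cd}{\ell(e)}-1\Bigr)\frac{\ell(\phi(e))}d\leqslant c.
\]
Letting $d\to\infty$ gives $\ell(\phi(e))\leqslant\ell(e)$. The other inequality follows by symmetry.
\end{proof}

\subsection{Cusps}

\begin{lem}\label{lem:cusp}
Let $e$ be a cusp of an analytically hyperbolic curve $X$. The points of $e$ lying below a node of some Galois covering of $X$ accumulate at the open end of $e$.
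\end{lem}

\begin{proof}
Suppose that a depth function has a break on a cusp. By Proposition \ref{prop:depth}(3) and \eqref{eq:h}, the torsor has a node above the skeleton of every small annulus around the break. Points above nodes are nodes, so we may pass to a Galois closure. It is therefore enough to produce breaks near the end of $e$, possibly on a covering.

\emph{Infinite length.} Let $v$ be the node at the origin of $e$. Take a covering of degree prime to $p$ with genus at least $2$ above $v$, and with a cusp $e'$ of arbitrarily large degree $d$ above $e$. Apply Proposition \ref{prop:wave}, with $m=1$, to the initial segment of $e'$ of length $c/2$. The resulting covering is Galois of degree prime to $p$ and splits over this segment, so it splits over all of $e'$. On a lift of $e'$ we get a bounded depth function which equals $c-t$ for $t\leqslant c/2$. It must have a break, and this lies above a point of $e$ at distance at least $dc/2$ from $v$.

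\emph{Finite length.} Choose points $x_1,x_2,\dots$ of type $2$ on $e$, tending monotonically to its end. Keep the part of $X$ retracting onto $x_1$ and beyond, and fill in the point of $C_{x_1}$ facing $v$. The result is an increasing union of closed disks $W_i$, with boundary $x_i$. It falls under Proposition \ref{prop:patch}, with $G=1$.

Let $T_i$ be a coordinate of norm $1$ on $W_i$ which vanishes in the added disk. For $m$ prime to $p$, let $f_i$ be the class of $1+\varpi^{c/2}T_i^m$. Its depth on $[x_1,x_i]$ is $\max(0,c/2-m\,d(\cdot,x_i))$. All the restrictions $f_j|_{W_i}$, for $j\geqslant i$, lie in $H_{c/2}(i)$.

Take $m$ so large that $x_2$ is at distance more than $c/m$ from the end. Take $n_0$ such that $x_{n_0}$ is at distance less than $c/2m$ from the end. By Proposition \ref{prop:patch}, some $f_i|_{W_{n_0}}$ extends to the whole union. Its depth vanishes on $[x_1,x_2]$ and has a break within $c/m$ of the end. It is trivial on the annulus between $x_1$ and $x_2$, so it glues with the trivial torsor to give a class on $X$. Now let $m\to\infty$.
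\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{B}]
Let $Y\to X$ be a Galois covering with group $G$. Consider the nodes and vicinal edges of $Y$ lying above $S^\an(X)$. Their quotient by $G$ is a subgraph $\Gamma_Y$ of a subdivision of $S^\an(X)$. It consists of the truncated skeleton and of an initial part of each cusp. The image of an edge $e'$ has length $|G_{e'}|\,\ell(e')$, where $G_{e'}$ is the stabiliser of $e'$.

Let $Y_1,Y_2$ be corresponding Galois coverings. By Proposition \ref{prop:vicinal}, the equivariant isomorphism between their truncated skeletons is an isometry. By Lemma \ref{lem:transfer}(1), it induces an isometry $\Gamma_{Y_1}\iso\Gamma_{Y_2}$. The same lemma shows that these isometries are compatible when the covering grows. By Lemma \ref{lem:cusp}, the union of the $\Gamma_Y$ is all of $S^\an(X)$. We obtain an isometry $S^\an(X_1)\iso S^\an(X_2)$ extending $\phi$, and the construction is functorial in $\varphi$.
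\end{proof}

The analytification of a hyperbolic algebraic curve is analytically hyperbolic. Its truncated skeleton is the dual graph of the stable reduction, metrised by the thicknesses of the nodes. This gives the corollary stated in the introduction.

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $\pi_1^\tp(\CC_1)\simeq\pi_1^\tp(\CC_2)$. On $\mathbb G_m^\an$ every depth function is convex and bounded on $\mathbb R$, hence constant, so $\kappa$ vanishes identically.

Any other annulus has a finite end, which we may take to be the outer one. Choose a point $x$ of type $2$ on the skeleton as follows: it is the boundary point if this end is closed, and is at distance less than $c$ from the end otherwise. Choose $a$ with $\val(aT)=c$ at $x$. The class of $1+aT$ has $\kappa=1$. Its residual covering at $x$ is an Artin--Schreier covering $y^p-y=z$, so the point above $x$ is a hyperbolic node.

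Thus $\CC_1\simeq\mathbb G_m^\an$ if and only if $\CC_2\simeq\mathbb G_m^\an$, and we may exclude this case. Using the torsor above at each finite end, we see that both annuli have an analytically hyperbolic covering. Hence there are corresponding Galois coverings $Y_1,Y_2$, with group $G$, which are both analytically hyperbolic. Theorem \ref{B} gives a $G$-equivariant isometry $S^\an(Y_1)\iso S^\an(Y_2)$.

Every cusp of $Y_i$ lies above $S^\an(\CC_i)$. A vicinal edge does so if and only if its group has non-trivial image in $\Pi'(\CC_i)\simeq\widehat\Z^{(p')}$. By Theorem \ref{A}, either both lengths are $0$, in which case both annuli are isomorphic to $\{|T|=1\}$, or both are positive. In the second case, the isometry matches the preimages of the two skeletons, since these are the closures of the edges just described.

Divide by $G$, and multiply the length of each edge by the order of its stabiliser. We obtain an isometry $S^\an(\CC_1)\iso S^\an(\CC_2)$. It sends the image of a node, which is a point of type $2$, to the image of a node. Choose coordinates such that $|T|=1$ at these two points. The defining intervals then satisfy $I_2=I_1$ or $I_2=I_1^{-1}$, so $\CC_1\simeq\CC_2$. The converse is clear.
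\end{proof}

\end{document}
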